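\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\qQ}{\mathcal{Q}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\Gm}{\Gamma_{\mathrm{mir}}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Imm}{Im}
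\DeclareMathOperator{\Ree}{Re}

\begin{document}

\title[Derived symmetries of quintic 3-folds]{Derived symmetries of quintic 3-folds and Donaldson-Thomas invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the derived autoequivalences of a smooth quintic 3-fold which preserve the large volume component of its space of stability conditions. For the Fermat quintic we show that, modulo every integer, they induce exactly the monodromy group of the mirror family. For an arbitrary smooth quintic the same holds up to an index dividing $30$. The main tools are relative moduli spaces of Bridgeland stable objects and the $K$-theory of the universal quintic. They also give congruences for Donaldson-Thomas invariants, valid in all ranks and all chambers. It follows that the Donaldson-Thomas invariants of a general quintic are not preserved by autoequivalences, even up to wall-crossing.
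\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and background}
Let $X$ be a smooth projective Calabi-Yau 3-fold and $N(X)$ its numerical Grothendieck group. Assuming the Bogomolov-Gieseker type inequality of~\cite{BMT}, Piyaratne and Toda~\cite{PT} constructed Donaldson-Thomas (DT for short) invariants
\[
\DT_{\sigma}(\gamma), \qquad \sigma\in\Stab^{\dag}(X),\ \gamma\in N(X),
\]
on the connected component $\Stab^{\dag}(X)$ of Bridgeland's space~\cite{Br1} which contains the large volume limit. Such a component, with proper moduli spaces, is now known to exist on every projective variety~\cite{Li2, LLL}.

A main reason for introducing these invariants was to let derived autoequivalences constrain DT theory~\cite{TodICM, OPT}. Every autoequivalence $\Phi$ satisfies $\DT_{\Phi\sigma}(\Phi_*\gamma)=\DT_{\sigma}(\gamma)$. This becomes a non-trivial relation once we can return from $\Phi\sigma$ to $\sigma$ by wall-crossing. So the relevant group is the stabilizer $\Aut^{\dag}(X)$ of $\Stab^{\dag}(X)$, together with its image
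\[
\Gamma^{\dag}(X)\subset\Sp(N(X)).
\]

From now on $X\subset\mathbb{P}^4$ is a smooth quintic. Let $L$ and $T$ be the actions on $N(X)\cong\ZZ^4$ of $\otimes\oO_X(1)$ and of the spherical twist $T_{\oO_X}$. Then
\[
\Gm=\langle -1,L,T\rangle
\]
is the monodromy group of the mirror quintic family, with $-1$ adjoined. The expected relation between stability conditions and the stringy K\"ahler moduli space (see~\cite{Br3}) suggests the following.

\begin{conj}\label{conj}
We have $\Gamma^{\dag}(X)=\Gm$.
\end{conj}

The difficulty is that no global description of $\Stab^{\dag}(X)$ is available. To our knowledge it was not even known that $\Gamma^{\dag}(X)\neq\Sp(N(X))$.

\subsection{Main result}
We write a bar for the closure in $\Sp(N(X)\otimes\widehat{\ZZ})$. The group $\overline{\Gm}$ has index $2^7\cdot3^3\cdot5^8\cdot13$ there.

\begin{thm}\label{thm:main}
Let $X$ be a smooth quintic 3-fold.
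\begin{enumerate}
\item We have $\Gm\subset\Gamma^{\dag}(X)$, and the index of $\overline{\Gm}$ in $\overline{\Gamma^{\dag}(X)}$ divides $30$.
\item If $X$ is the Fermat quintic, then $\overline{\Gamma^{\dag}(X)}=\overline{\Gm}$. That is, Conjecture~\ref{conj} holds modulo every positive integer.
\end{enumerate}
\end{thm}

We do not prove Conjecture~\ref{conj} itself. The group $\Gm$ has infinite index in $\Sp(N(X))$ by~\cite{BT}, so congruences alone cannot characterize it.

The idea of the upper bound is as follows. A path from $\sigma$ to $\Phi\sigma$ lifts to the universal family of quintics near $X$. The relative moduli space of the objects $\Phi(\oO_x)$ then spreads the kernel of $\Phi$ over this family, with no base change. But the fiber square of the universal quintic carries very few $K$-theory classes, and this forces the congruences.

\subsection{Donaldson-Thomas invariants}
Let $\Lambda\subset N(X)$ be the subgroup generated by line bundles. It has index $25$.

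\begin{thm}\label{thm:DT}
Let $\sigma\in\Stab^{\dag}(X)$ and $\gamma\in N(X)$, and suppose that all $\sigma$-semistable objects of class $\gamma$ are stable.
\begin{enumerate}
\item If $\gamma\notin\Lambda$, then $25$ divides $\DT_{\sigma}(\gamma)$.
\item If $\gamma\notin\Lambda+\ZZ[\oO_x]$, then $125$ divides $\DT_{\sigma}(\gamma)$.
\item If $\DT_{\sigma}(\gamma)$ is prime to $5$, then modulo $5\Lambda$ the class $\gamma$ is a multiple of some $[\oO_X(k)]$ or of $5[\oO_x]$.
\end{enumerate}
\end{thm}

The exponents are sharp, as the values $200$ for points and $2875$ for lines show.

\begin{cor}\label{cor:DT}
Suppose that $X$ contains a line $\ell$ with normal bundle $\oO(-1)^{\oplus2}$, as a general quintic does. Put $\Phi=T_{\oO_{\ell}}$ and $\gamma=[\oO_X]$. Then $\DT_{\sigma_1}(\gamma)=1$ for some $\sigma_1\in\Stab^{\dag}(X)$, while $\DT_{\sigma}(\Phi_*\gamma)$ is divisible by $125$ in every chamber of $\Stab^{\dag}(X)$.
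\end{cor}

Thus the action of $\Phi$ on DT invariants cannot be undone by wall-crossing.

\subsection{Relation to the existing works}
For abelian 3-folds, reduced DT invariants are invariant under all autoequivalences up to wall-crossing~\cite{OPT}. Corollary~\ref{cor:DT} shows that this fails for quintics. Nordskova~\cite{Nor} proved that the stability space of a very general quintic is disconnected; see also Ouchi-Yoshida~\cite{OY}. The mechanism there is that automorphisms and Galois symmetries fix $\Stab^{\dag}(X)$ pointwise, and we use a relative form of it. Disconnectedness by itself does not bound $\Gamma^{\dag}(X)$, and it does not distinguish the DT invariants of different components.

Gepner type stability conditions on quintics are constructed in~\cite{OAI, ALT}; we do not use them. The index of the congruence closure of the mirror monodromy group was found by computer in~\cite{DFH}, and Proposition~\ref{prop:closure} gives the explicit description which we need. Divisibility by $125$ is known for genus zero instanton numbers of degree prime to $5$~\cite{LY}. It also appears in~\cite[Appendix~D.3]{MSW} for stable pairs and certain rank zero invariants. Lemma~\ref{lem:Fr} is a $K$-theoretic form of the projective bundle argument for the Franchetta property (see~\cite{FLV}).

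\subsection{Plan of the paper}
Section~\ref{sec:lattice} describes $\overline{\Gm}$. Section~\ref{sec:stab} collects what we need on stability conditions. In Section~\ref{sec:twist} we show that $\Gm\subset\Gamma^{\dag}(X)$. Theorem~\ref{thm:DT} is proved in Section~\ref{sec:DT}, and Theorem~\ref{thm:main} in Section~\ref{sec:proof}.

\subsection{Notations and conventions}
We work over $\CC$, and all functors are derived. We write $\oO=\oO_X$ and $e_k=[\oO(k)]$, and $H$ is the hyperplane class. Stability conditions are numerical and satisfy the support property. The \emph{stable factors} of an object are the Jordan-H\"older factors of its Harder-Narasimhan (HN for short) factors. We fix a norm on $N(X)_{\mathbb{R}}$.

\section{The mirror monodromy group}\label{sec:lattice}
In this section we describe $\overline{\Gm}$ by congruences.

\subsection{The lattice of line bundles}
The group $\Lambda$ is freely generated by $e_0$ over $\ZZ[L]/(L-1)^4$. Put $\langle\, ,\rangle=\chi/5$. By Riemann-Roch,
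\[
\langle e_i,e_{i+k}\rangle=(k^3+5k)/6 .
\]
The classes $d_k=e_{k+1}-e_k$ and $c_k=d_{k+1}-d_k$ satisfy $\langle d_i,d_j\rangle=i-j$, $\langle d_i,c_j\rangle=-1$ and $\langle c_i,c_j\rangle=0$. One checks that
\begin{equation}\label{chain}
e_0,\quad d_0,\quad c_{-1},\quad d_0-c_0+c_{-1}
\end{equation}
is an $A_4$-chain: neighbors pair to $\pm1$, and the other pairings vanish. In particular $\langle\, ,\rangle$ is unimodular on $\Lambda$. We have
\begin{equation}\label{N}
N(X)=\Lambda+\tfrac15(L-1)^2\Lambda .
\end{equation}
Indeed the right side is generated by $\Lambda$, a line and a point, and it is unimodular for $\chi$.

For $y\in\Lambda$ we set $\tau_y(x)=\langle y,x\rangle y$ and $\tau_k=\tau_{e_k}$. Then $L^kTL^{-k}=1-5\tau_k$. Since $e_{k+4}\equiv e_k$ modulo $2$, there is a unique quadratic form $q$ on $\Lambda/2\Lambda$ with polar form $\langle\, ,\rangle$ and $q(e_k)=1$ for all $k$.

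\subsection{Reduction modulo 5}
We identify $\Lambda/5\Lambda$ with $\FF_5[H]/H^4$, so that $e_k=e^{kH}$. Then $\langle x,y\rangle$ is the coefficient of $H^3$ in $x(-H)y(H)$. Multiplication by $H$ or $H^3$ lies in $\mathfrak{sp}=\mathfrak{sp}(\Lambda/5\Lambda)$, while multiplication by $H^2$ does not. Let $\ww\subset\mathfrak{sp}$ be the span of the $\tau_k$, and put $\ww^+=\ww+\FF_5H^3$.

\begin{lem}\label{lem:w}
\begin{enumerate}
\item We have $\dim\ww=5$, $H\in\ww$ and $H^3\notin\ww$.
\item If $\tau_y\in\ww^+$, then $y\in\Lambda/5\Lambda$ is a multiple of some $e_k$ or of $H^3$.
\item We have $\ww+[\ww,\ww]=\mathfrak{sp}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $y=\sum y_iH^i/i!$, and identify $\mathfrak{sp}$ with symmetric matrices by $\tau_y\mapsto(y_iy_j)$. Then $\tau_k=(k^{i+j})$. So $\ww$ consists of the Hankel matrices $(s_{i+j})$ with $s_1=s_5$ and $s_2=s_6$. The element $H^3=-\tau_{H^3}$ is the Hankel matrix with only $s_6\neq0$. For $0\le n\le6$, the sum $\sum_{k\in\FF_5}k^n$ is $-1$ if $n=4$ and zero otherwise. This gives $\sum_k\tau_k=H$, and (i) follows. If $(y_iy_j)$ is a Hankel matrix, then $y$ lies on the cone over the twisted cubic, which gives (ii). Finally
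\[
[\tau_i,\tau_j]=\langle e_i,e_j\rangle(\tau_{e_i+e_j}-\tau_i-\tau_j),
\]
and $\langle e_i,e_j\rangle\neq0$ in $\FF_5$ for $i\not\equiv j$. This gives (iii).
\end{proof}

\subsection{The congruence closure}
Let $G^+\subset\Sp(\Lambda\otimes\widehat{\ZZ})$ consist of the elements $g$ such that
\begin{equation}\label{cong}
g\equiv\pm L^j(1+5A)\pmod{25}\qquad\text{for some } j\in\ZZ,\ A\in\ww^+.
\end{equation}
Let $G^0\subset G^+$ consist of those which preserve $q$ and have $A\in\ww$. These are groups, as $L$ normalizes $\ww$ and $\ww^+$, and $L^5\equiv1+5H$ modulo $25$.

\begin{prop}\label{prop:closure}
We have $\overline{\Gm}=G^0$ and $[G^+:G^0]=30$.
\end{prop}
\begin{proof}
The generators of $\Gm$ lie in $G^0$. Conversely, $\overline{\Gm}$ contains $1+5c\tau_k$ for all $c\in\widehat{\ZZ}$. So it contains $\prod_pG_p$, where $G_p\subset\Sp(\Lambda\otimes\ZZ_p)$ is topologically generated by the $1+5c\tau_k$ with $c\in\ZZ_p$.

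For $p\neq5$, the group $G_p$ contains the group generated by the $1+\tau_k$. If a group contains $1+\tau_x$ and $1+\tau_y$ with $\langle x,y\rangle=\pm1$, then it contains $1+\tau_{x\pm y}$. Hence $G_p$ contains the transvections of the chain (\ref{chain}). By A'Campo~\cite{AC}, these generate a subgroup of index $6$ in $\Sp(\Lambda)$ which contains the congruence subgroup of level $2$. This subgroup preserves $q$. The orbit of $q$ has $6$ or $10$ elements, so the subgroup is the stabilizer of $q$. Thus $G_2$ is the stabilizer of $q$, and $G_p=\Sp(\Lambda\otimes\ZZ_p)$ for $p\neq2,5$.

Let $K_n\subset\Sp(\Lambda\otimes\ZZ_5)$ be the subgroup of level $5^n$. The image of $G_5$ in $K_1/K_2=\mathfrak{sp}$ is $\ww$. By Lemma~\ref{lem:w} (iii), fifth powers and commutators of elements of $G_5$ span $K_2/K_3$. Their iterated fifth powers span every $K_n/K_{n+1}$ with $n\ge2$, so $K_2\subset G_5$. Therefore $G^0$ is generated by $\prod G_p$, $-1$ and $L$. The index is $6\cdot5$.
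\end{proof}

The index of $G^0$ in $\Sp(\Lambda\otimes\widehat{\ZZ})$ is $6\cdot5^5\cdot|\Sp_4(\FF_5)|/10=2^7\cdot3^3\cdot5^8\cdot13$. Its index in $\Sp(N(X)\otimes\widehat{\ZZ})$ is the same, because the two ambient groups are conjugate by a similitude and so have equal Haar measure.

\section{Stability conditions on quintic 3-folds}\label{sec:stab}
\subsection{Double tilts}
For $\beta\in\mathbb{R}$ put $v_i=H^{3-i}\ch_i^{\beta H}$. We recall the following results of Li~\cite[Theorem~1.3]{Li1} and Bayer-Macr\`i-Stellari~\cite[Section~8]{BMS}. For $\alpha>1/2$ and $a>\alpha^2/6+\alpha|b|/2$, the double tilted heart $\aA_{\alpha,\beta}$ and the central charge
\[
Z=(-v_3+bv_2+av_1)+i\,(v_2-\alpha^2v_0/2)
\]
form a continuous family of stability conditions. Tilt semistable objects with $\Imm Z=0$ and $v_1>0$ satisfy $v_3\le\alpha^2v_1/6$. Let $\Sigma$ be the subfamily $b=0$. On $\Sigma$, semistable objects satisfy
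\begin{equation}\label{QK}
Q_K=K(v_1^2-2v_0v_2)+4v_2^2-6v_1v_3\ge0\qquad(\alpha^2\le K\le6a),
\end{equation}
and $Q_K$ is negative definite on $\ker Z$ for $\alpha^2<K<6a$.

We define $\Stab^{\dag}(X)$ as the component containing this family. It is preserved by shifts and by $\otimes\oO(1)$. It is the distinguished component of~\cite{LLL} (see~\cite{CF} and~\cite[Section~5]{OY}).

We will mostly use $\alpha=1$, $\beta=-1$ and $\aA=\aA_{1,-1}$. Put
\[
x=v_1-2v_2,\qquad y=v_1+2v_2,\qquad z=v_1/6-v_3,
\]
\[
Z_t=z+x+ty+i\,(v_2-v_0/2).
\]
Then $\sigma_t=(Z_t,\aA)$ is in the family for $t>0$, and $\sigma_1\in\Sigma$. Note that $Z_t(e_0)=10t$.

Let $m(E)$ be the mass of $E$ for $\sigma_1$. It is subadditive in triangles~\cite{Ike}. It is comparable with the mass for any other point of $\Stab^{\dag}(X)$~\cite[Section~8]{Br1}. By the mass-Hom bound~\cite[Theorem~7.5]{LLL}, for each $k$ there is a constant $C_k$ with
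\begin{equation}\label{massHom}
\textstyle\sum_ih^i(E(k))\le C_k\,m(E)\qquad\text{for all }E\in D^b(X).
\end{equation}

\begin{lem}\label{lem:two}
The $\sigma_1$-semistable objects of phase $1$ and class $[\oO_x]$ are the skyscraper sheaves. The only one of class $-e_0$ is $\oO[1]$. All of these are stable.
\end{lem}
\begin{proof}
An object of phase $1$ is an extension of a zero-dimensional sheaf $Q$ by $F[1]$, where $F$ is zero or tilt semistable with $\Imm Z(F)=0$ and $v_1(F)>0$. For the class $[\oO_x]$ we get $F=0$, and the same holds for any stable factor. This proves the assertions on points.

The sheaf $\oO$ is tilt stable, so $\oO[1]$ has phase $1$. For any object of class $-e_0$ we have $[F]=e_0+[Q]$. The inequality $v_3\le v_1/6$ is an equality for $e_0$, so $Q=0$. Now $v_1(F)=5$ is the least positive value of $v_1$. Hence the kernel of the map from $F$ to the torsion free quotient of $\hH^0(F)$ has $v_1=0$, and it vanishes by tilt semistability. So $F$ is torsion free of class $e_0$, that is $F=\oO$. If $\oO[1]$ were not stable, then all but one of its stable factors would be zero-dimensional, and the remaining one would violate $v_3\le v_1/6$.
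\end{proof}

Since $Q_K(e_k)=0$, line bundles are stable throughout $\Sigma$ (see~\cite[Appendix~A]{BMS}).

\subsection{Families}
Let $S$ be the spectrum of the local ring of a smooth variety at a closed point. Let $\xX\to S$ be a smooth polarized family with closed fiber $X$. We allow an action of a finite group $G$ on this family.

We use the following results of~\cite[Theorems~1.3, 1.4, 22.2 and Corollary~1.5]{BLM}. The double tilt $\sigma_1$ extends to a stability condition over $S$. For any stability condition over $S$, the stack of semistable objects of given class and phase has a good moduli space which is proper over $S$. Finally, if a quadratic form $Q$ gives its support property, then it deforms along any path of central charges whose kernels are negative definite for $Q$.

\begin{lem}\label{lem:lift}
Every $\sigma\in\Stab^{\dag}(X)$ extends to a $G$-invariant stability condition over $S$.
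\end{lem}
\begin{proof}
Choose a path $\rho_s$ from $\sigma_1$ to $\sigma$, with central charges $W_s$. By compactness there is $C$ such that $Q_s=C|W_s|^2-\|\cdot\|^2$ is non-negative on $\rho_s$-semistable classes for all $s$. There is also $\delta>0$ such that $Q_s$ is negative definite on $\ker W_{s'}$ whenever $|s'-s|\le\delta$.

Suppose that the path is lifted over $S$ up to time $s$. A non-empty proper space over $S$ meets the closed fiber. So $Q_s$ gives the support property over $S$, and the lift continues up to $s+\delta$. Thus the whole path lifts. The group $G$ fixes the starting point and acts trivially on $N(X)$. It fixes the end point by uniqueness of the lift.
\end{proof}

If a class has no strictly semistable objects on $X$, then it has none on any fiber, by openness of stability and properness. Its moduli stack is then a $\mathbb{G}_m$-gerbe over a proper algebraic space $M\to S$.

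\section{The spherical twist by the structure sheaf}\label{sec:twist}
The aim of this section is the following proposition, which gives $\Gm\subset\Gamma^{\dag}(X)$.

\begin{prop}\label{prop:twist}
The twist $T_{\oO}$ preserves $\Stab^{\dag}(X)$.
\end{prop}

As for K3 surfaces~\cite{Br2}, we go around the locus where $\oO$ is massless. For this we must know that no other stable object has a class close to $\mathbb{R}e_0$.

\subsection{A gap around the structure sheaf}
Consider objects $E_n$ and numbers $r_n>0$ with $[E_n]/r_n\to e_0$. We call $(E_n)$ \emph{concentrated} at $\sigma\in\Sigma$ if $E_n$ is an iterated extension of objects of total mass $o(r_n)$ and of one object $E_n'$ whose $\sigma$-phases all tend to the phase of $\oO$.

\begin{lem}\label{lem:conc}
If $(E_n)$ is concentrated at $\sigma_1$, then it is concentrated at every point of $\Sigma$ with $\beta\neq0$.
\end{lem}
\begin{proof}
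Suppose that it is concentrated at $\sigma$, and let $\sigma'\in\Sigma$ be close to $\sigma$. Put $f=\Imm(Z\cdot\overline{Z(e_0)})$, and define $f'$ similarly from $Z'$. For large $n$, the $\sigma'$-HN factors of $E_n'$ have phases within $1/8$ of that of $\oO$. Let $u_i$ be their classes. Let $A_n$ be the part of $E_n'$ with phases above that of $\oO$, and put $h_n=f'(A_n)$. Then $\sum|f'(u_i)|=2h_n+o(r_n)$. So it suffices to show that $h_n=o(r_n)$.

Take $K$ in the open interval attached to $\sigma'$, and let $l_K=Q_K(e_0,\cdot)$ be the polar form. Write $u_i=\lambda e_0+u$ with $\lambda=\Ree(Z'(u_i)/Z'(e_0))$. As $Q_K$ is negative definite on $\ker Z'$, we have $Q_K(u)\le Cf'(u_i)^2$. Also $|f'(u_i)|\le C\lambda$, and
\[
0\le Q_K(u_i)=2\lambda\,l_K(u_i)+Q_K(u).
\]
Hence $l_K(u_i)\ge-C|f'(u_i)|$. Here and below $C$ denotes constants which are locally uniform in $\sigma'$. Since $\sum l_K(u_i)=o(r_n)$, we get
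\[
|l_K(A_n)|\le Ch_n+o(r_n).
\]
On the other hand, the $\sigma$-phases of $A_n$ are at most the largest $\sigma$-phase of $E_n'$. So $f(A_n)\le o(r_n)$, and
\[
h_n\le(f'-f)(A_n)+o(r_n).
\]
It follows that $h_n=o(r_n)$, provided that $f'-f$ is a combination of $f'$, $l_K$ and $l_{K'}$ with small coefficients, for two fixed values $K\neq K'$.

To check this, identify a linear form with its value on $e^{sH}$, which is a polynomial of degree at most $3$ in $s$. Both $f$ and $f'$ have a simple zero at $s=0$. The form $l_K-l_{K'}$ is a non-zero multiple of $s^2$. If $\beta\neq0$, then $l_K$ and $l_{K'}$ span $\langle s^2,s^3\rangle$. So concentration propagates within each of the regions $\beta<0$ and $\beta>0$. To pass between them, fix $\alpha$ and $a$, and take $\beta=-\delta$ for $\sigma$ and $\beta=\delta$ for $\sigma'$. Then $f'(s)=-f(-s)$. So $f'-f$ is a multiple of $s^2$, which tends to zero with $\delta$.
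\end{proof}

\begin{lem}\label{lem:gap}
There is an open cone around $\mathbb{R}e_0\setminus\{0\}$ which contains no class of a $\sigma_1$-stable object, other than the shifts of $\oO$.
\end{lem}
\begin{proof}
Otherwise there are $\sigma_1$-stable objects $E_n\not\cong\oO$ forming a sequence concentrated at $\sigma_1$. Take $\alpha=3/4$ and $\beta=\pm1$, and let $a$ decrease to $\alpha^2/6$. With $s=k-\beta$ we have
\[
Z(e_k)\to\tfrac56(s^2-\alpha^2)(-s+3i).
\]
The heart contains $\oO(k)$ for $s>0$, $\oO(k)[1]$ for $s=0$, and $\oO(k)[2]$ for $s<0$. For $a$ close to $\alpha^2/6$ and $|k|\le2$, the phases of these objects therefore increase with $k$.

We apply Lemma~\ref{lem:conc} at these two points, together with Serre duality and (\ref{massHom}). Up to errors $o(r_n)$, the cohomology of
\[
E_n(-2),\quad E_n(-1),\quad E_n(1),\quad E_n(2)
\]
lies in the degrees $\{3\}$, $\{2,3\}$, $\{0,1\}$, $\{0\}$ respectively. Their Euler characteristics are $-15r_n$, $-5r_n$, $5r_n$, $15r_n$, up to $o(r_n)$.

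Four general linear forms give an exact Koszul complex
\[
0\to\oO(-2)\to\oO(-1)^{\oplus4}\to\oO^{\oplus6}\to\oO(1)^{\oplus4}\to\oO(2)\to0.
\]
For any object $E$, its spectral sequence yields
\begin{align*}
4h^0(E(1))&\le h^0(E(2))+6h^0(E)+4h^1(E(-1))+h^2(E(-2)),\\
4h^3(E(-1))&\le h^3(E(-2))+6h^3(E)+4h^2(E(1))+h^1(E(2)).
\end{align*}
So $6h^0(E_n)$ and $6h^3(E_n)$ are both at least $5r_n-o(r_n)$. Hence there are non-zero maps $\oO\to E_n$ and $E_n\to\oO$ for large $n$. Both objects are stable, so $E_n\cong\oO$. This is a contradiction.
\end{proof}

In the rest of this section, a stable object is called \emph{heavy} if it is not a shift of $\oO$.

\begin{lem}\label{lem:heavy}
There is $C$ such that $m(E)\le C|Z_t(E)|$ for all $t\in(0,1]$ and all heavy $\sigma_t$-stable objects $E$.
\end{lem}
\begin{proof}
On $\ker\Imm Z_t$ we have $Q_K=(K-1)xy+3(x+y)z$. On $\ker Z_t$, the inequalities (\ref{QK}) for $K=1$ and $K=13$ become
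\[
(x+y)(x+ty)\le0,\qquad(x+y)(x+ty)\le4xy.
\]
Let $t\in[0,1]$. If $y=0$, then $x=z=0$. If $y=1$, then $-1\le x\le-t$ and $x\le(x+1)(x+t)\le4x$, so $x=z=0$. Thus all solutions lie in $\mathbb{R}e_0$. By Lemma~\ref{lem:gap} and compactness, there is $c>0$ with
\begin{equation}\label{unif}
|Z_t(F)|\ge c\,m(F)\qquad\text{for all }t\in[0,1]\text{ and all heavy $\sigma_1$-stable }F.
\end{equation}

Let $E\in\aA$ be a heavy $\sigma_t$-stable object. If its phase is $1$, then it is $\sigma_1$-stable and we are done. Otherwise its $\sigma_1$-stable factors have phases in $(0,1)$, so they are heavy. Fix $\delta$ with $\sin\pi\delta<c/2$. Let $E'\subset E$ be the part with $\sigma_1$-phases above $1-\delta$. For its stable factors $F$, (\ref{unif}) and continuity in $t$ give $\Ree Z_t(F)\le-c\,m(F)/2$. The stability of $E$ then gives
\[
c\,m(E')/2\le-\Ree Z_t(E')\le|Z_t(E)|.
\]
The quotient of $E$ with phases below $\delta$ is bounded in the same way. The remaining factors have total mass at most $\Imm Z_t(E)/\sin\pi\delta$.
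\end{proof}

\subsection{A loop around the massless locus}
Choose a path $w_{\theta}\in\Hom(N(X),\CC)$, $\theta\in[-1,1]$, with
\[
w_0=y,\qquad w_{\theta}(e_0)=10e^{i\pi\theta},\qquad w_1=w_{-1}\circ T^{-1}.
\]
Put $W_{\theta}=Z_0+\varepsilon w_{\theta}$. Below, $C$ denotes constants independent of $\varepsilon$.

\begin{lem}\label{lem:loop}
For small $\varepsilon>0$, the path $W_{\theta}$ lifts to a path $\rho_{\theta}$ in $\Stab^{\dag}(X)$ with $\rho_0=\sigma_{\varepsilon}$, and $\oO$ is $\rho_{\theta}$-stable of phase $\theta$. Every heavy $\rho_{\theta}$-stable object $E$ of phase $\phi$ satisfies $m(E)\le C|W_{\theta}(E)|$. It is an iterated extension of shifts of $\oO$ and of $\sigma_{\varepsilon}$-stable objects with phases within $C\varepsilon$ of $\phi$.
\end{lem}
\begin{proof}
For $\theta=0$ this is Lemma~\ref{lem:heavy}. It suffices to pass from $\rho=\rho_{\theta}$ to $\rho'=\rho_{\theta'}$ when $|\theta'-\theta|\le1/100$. Write $W$ and $W'$ for the two central charges. The ratio $|W'-W|/|W|$ is at most $\pi/100$ on $\oO$, and at most $C\varepsilon$ on heavy $\rho$-stable objects. By Bridgeland's deformation theorem~\cite[Theorem~7.1]{Br1}, $\rho'$ exists, and its slicing is at distance less than $1/20$ from that of $\rho$.

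Split $\oO$ into $\rho'$-stable factors, and split these into $\rho$-stable factors. The resulting objects have phases within $1/10$ of $\theta$, so each has $|W|\le20\varepsilon$. For small $\varepsilon$ none of them is heavy. Comparing classes, there is only one. So $\oO$ is $\rho'$-stable.

Let $E$ be a heavy $\rho'$-stable object of phase $\phi$. Its $\rho$-stable factors are $n$ copies of one shift $P$ of $\oO$, and heavy objects of total mass $\mu\le C|W'(E)|$. By $\Ext^1(\oO,\oO)=0$ and (\ref{massHom}), both $\Hom(P,E)$ and $\Hom(E,P)$ have dimension at least $n-C\mu$. One of them vanishes. So $n\le C\mu$, and $m(E)\le C|W'(E)|$.

Let $F$ be the last heavy $\rho$-stable factor of $E$. With the factors after it, $F$ forms an extension of some $P^{\oplus r}$ by $F$. This has a direct summand $F'$ which is an extension of $P^{\oplus r'}$ by $F$, where $r'\le\dim\Ext^1(P,F)\le Cm(F)$. The fiber of $E\to F'$ has $\rho'$-phases within $1/10$ of $\phi$. Hence the $\rho'$-phases of $F'$ lie in $[\phi,\phi+1/10]$. Since $|W'(F')-W(F)|\le C\varepsilon|W(F)|$, the $\rho$-phase of $F$ is at least $\phi-C\varepsilon$. Dually, the first heavy factor has phase at most $\phi+C\varepsilon$. The last assertion for $\rho'$ now follows from that for $\rho$.
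\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
We show that $\rho_1=T_{\oO}\rho_{-1}$. They have the same central charge. Since $T_{\oO}(\oO)=\oO[-2]$, the simple object $P=\oO[1]$ of $\aA$ is stable of phase $2$ for both. The last assertion of Lemma~\ref{lem:loop} also holds for both, because $T_{\oO}$ only modifies an object by shifts of $\oO$. We may assume that $C\varepsilon<1/4$.

Let $E$ be stable of phase at least $1/4$ for one of them. Then $\hH^i_{\aA}(E)$ is a sum of copies of $P$ for $i\ge1$. It vanishes for $i\ge2$, as $\Hom(E,P[k])=0$ for $k\le-2$. Let $F$ be stable of phase at most $-1/4$ for one of them. Then $\hH^i_{\aA}(F)$ is a sum of copies of $P$ for $i\le0$. As $\Hom(P[k],F)=0$ for $k\ge-2$, these objects vanish, and $\Hom(P,\hH^1_{\aA}(F))=0$. Therefore $\Hom(E,F)=0$.

Let $\pP$ and $\qQ$ be the two slicings, in either order. We obtain
\[
\pP(>1/2)\subset\qQ(>-1/4),\qquad\qQ(\le1/2)\subset\pP(<5/4).
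\]
For $E\in\pP(>1/2)$, take the triangle $A\to E\to B$ with $A\in\qQ(>1/2)$ and $B\in\qQ((-1/4,1/2])$. Since $A[1]\in\pP(>3/4)$, we have $B\in\pP((1/2,5/4))$. These two ranges of phases give disjoint sectors for the central charge, so $B=0$. By symmetry $\pP(>1/2)=\qQ(>1/2)$, and the two stability conditions agree.
\end{proof}

\section{Congruences for Donaldson-Thomas invariants}\label{sec:DT}
In this section we describe the correspondences on the universal quintic, and deduce Theorem~\ref{thm:DT}.

\subsection{The universal quintic}\label{subsec:univ}
We use a Severi-Brauer scheme $\mathbf{P}\to B_0$ of relative dimension $4$ with an action of a finite group $G$, in two cases.
\begin{itemize}
\item[(a)] $X$ is arbitrary and $G=1$. The base is $B_0=\mathbb{G}_m^2$, and $\mathbf{P}$ is attached to the cyclic algebra of degree $5$ defined by the two coordinates.
\item[(b)] $X$ is the Fermat quintic, $B_0$ is a point and $\mathbf{P}=\mathbb{P}^4$. The group is $G=\widetilde{G}/\mu_5$, where $\widetilde{G}=\mu_5^5\rtimes\mathfrak{S}_5$.
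\end{itemize}
In both cases $\oO(1)$ is only a twisted line bundle on $[\mathbf{P}/G]$. We say that a twisted vector bundle $U$ on $[B_0/G]$ has \emph{weight $k$} if $U\otimes\oO(k)$ is untwisted. If $5\nmid k$, then the rank of $U$ is divisible by $5$. In (a) this holds because the cyclic algebra is generically a division algebra. In (b) it holds because $\widetilde{G}$ contains the Heisenberg group.

Let $B\to B_0$ be the projective bundle of anticanonical divisors in the fibers of $\mathbf{P}$, and let $\xX_B\to B$ be the universal quintic. Choose a $G$-fixed point of $B$ with fiber $X$, and let $S$ be the spectrum of its local ring. Put $\xX=\xX_B\times_BS$.

\begin{lem}\label{lem:Fr}
The restriction to $X\times X$ of any class in $K_0^G(\xX\times_S\xX)$ has the form
\begin{equation}\label{kernel}
\Delta_*u+\sum_{i,j}U_{ij}\otimes\oO(-j)\boxtimes\oO(i),\qquad u=\sum_kU_k\otimes\oO(k),
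\end{equation}
for virtual bundles $U_k$ and $U_{ij}$ of weights $k$ and $i-j$. It acts on $H^3(X)$ by the integer $r=\operatorname{rk}u$. It preserves $\Lambda$, and its action there is congruent modulo $25$ to
\begin{equation}\label{action}
r+5(A+\kappa_2H^2+\kappa_3H^3),\qquad A\in\ww.
\end{equation}
Here $5\kappa_i$ is the coefficient of $H^i$ in $\ch(u)$.
\end{lem}
\begin{proof}
The diagonal in $\xX_B\times_B\xX_B$ is a projective bundle over $\mathbf{P}$. Quintics separate points, so its complement is a projective bundle over the complement of the diagonal in $\mathbf{P}\times_{B_0}\mathbf{P}$. Both tautological bundles come from $B$. We apply the localization sequence and the formulas for projective bundles and Severi-Brauer schemes~\cite{Qui, Tho}. They show that the Grothendieck group of equivariant coherent sheaves on $\xX_B\times_B\xX_B$ is generated by classes as in (\ref{kernel}), twisted by powers of $\oO_B(1)$. This group surjects onto $K_0^G(\xX\times_S\xX)$, which proves the first assertion.

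Since $H^5(X)=0$, the class (\ref{kernel}) acts on $H^3(X)$ by $r$. On $\Lambda$ it acts by
\[
\sum_k\operatorname{rk}(U_k)L^k+5\sum_{i,j}\operatorname{rk}(U_{ij})\langle e_j,\cdot\rangle e_i .
\]
We have $L^5\equiv1$ modulo $5$. By the divisibility of ranks, the first sum is congruent to $r+5\sum_{i=1}^3\kappa_iH^i$ modulo $25$. In the second sum only the terms with $i\equiv j$ modulo $5$ survive, and they lie in $5\ww$. Finally $H\in\ww$ by Lemma~\ref{lem:w}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:DT}}
\begin{proof}
We work in case (a). Let $M\to S$ be the moduli space of class $\gamma$ given by Lemma~\ref{lem:lift}, and let $\eE$ be its twisted universal complex. Let $\eta$ be the generic point of $S$. The relative obstruction theory of~\cite{HT} gives a virtual zero-cycle on $M_{\eta}$ with integer coefficients. Its degree is $\DT_{\sigma}(\gamma)$, by deformation invariance of virtual classes (cf.~\cite[Corollary~1.5]{BLM}). Write it as $\sum n_p[p]$.

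For a closed point $p\in M_{\eta}$, the complex $\eE_p^{\vee}\boxtimes\eE_p$ is untwisted, so we can push it forward to $\xX_{\eta}\times\xX_{\eta}$. We sum these classes with coefficients $n_p$, and extend the result to $\xX\times_S\xX$. On the geometric generic fiber, and hence on $X$, this class acts by zero on $H^3$, and by
\[
\DT_{\sigma}(\gamma)\,\chi(\gamma,\cdot)\,\gamma
\]
on $N(X)$. This operator lies in the symplectic Lie algebra, so $r=\kappa_2=0$ in (\ref{action}). Thus it preserves $\Lambda$ and lies in $5\ww^+$ modulo $25$.

Suppose that $\gamma\notin\Lambda$. Then $\gamma'=5\gamma$ lies in $\Lambda\setminus5\Lambda$, and the operator is $\DT_{\sigma}(\gamma)\tau_{\gamma'}/5$. This gives (i). If $125\nmid\DT_{\sigma}(\gamma)$, then $\tau_{\gamma'}\in\ww^+$. By (\ref{N}), $\gamma'$ is divisible by $H^2$ in $\Lambda/5\Lambda$. So it is a multiple of $H^3=5[\oO_x]$ by Lemma~\ref{lem:w} (ii), which gives (ii). If $\gamma\in\Lambda$, then the operator is $5\DT_{\sigma}(\gamma)\tau_{\gamma}$, and the same lemma gives (iii).
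\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DT}]
Lemma~\ref{lem:two} and $H^1(\oO)=0$ give $\DT_{\sigma_1}(e_0)=1$. The class $\Phi_*e_0=e_0+[\oO_{\ell}]$ is primitive, and it does not lie in $\Lambda+\ZZ[\oO_x]$. So Theorem~\ref{thm:DT} (ii) applies.
\end{proof}

\begin{cor}\label{cor:Lambda}
The group $\Gamma^{\dag}(X)$ preserves $\Lambda$.
\end{cor}
\begin{proof}
For $\Phi\in\Aut^{\dag}(X)$, the class $\Phi_*e_k$ has DT invariant $1$ at the point $\Phi(\sigma_1\otimes\oO(k))$ of $\Stab^{\dag}(X)$. So it lies in $\Lambda$ by Theorem~\ref{thm:DT} (i).
\end{proof}

\section{Autoequivalences preserving the component}\label{sec:proof}
In this section we complete the proof of Theorem~\ref{thm:main}. We keep the notation of Subsection~\ref{subsec:univ}.

\subsection{Spreading out the kernel}
\begin{prop}\label{prop:spread}
Let $\Phi\in\Aut^{\dag}(X)$. In both cases (a) and (b), there is a $G$-equivariant perfect complex on $\xX\times_S\xX$ whose closed fiber is the kernel of an autoequivalence $\Psi$ with $\Psi_*=\Phi_*L^j$ for some $j$.
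\end{prop}
\begin{proof}
Extend $\Phi\sigma_1$ over $S$ by Lemma~\ref{lem:lift}. Let $M\to S$ be the moduli space of class $\gamma=\Phi_*[\oO_x]$. It is proper and carries an action of $G$. By Lemma~\ref{lem:two} its closed fiber is $X$, and the kernel $\mathcal{K}$ of $\Phi$ is a universal complex there.

We first show that $M$ is smooth over $S$. Suppose that, over an Artinian subscheme of $S$, we have a deformation $Y$ of $X$ and a deformation of $\mathcal{K}$ to $Y\times\xX$. Along a small extension $Y$ lifts, because $X$ is unobstructed. The obstruction to lifting the kernel lies in $\Ext^2(\mathcal{K},\mathcal{K})$. Changing the lift of $Y$ changes this obstruction through the map
\[
H^1(T_X)\to\mathrm{HH}^2(X)\cong\Ext^2(\mathcal{K},\mathcal{K})
\]
(see~\cite{HT, TodDef, AT}). This map is bijective, since $H^2(\oO)=H^0(\wedge^2T_X)=0$. So the kernel lifts for a suitable lift of $Y$. Thus over every Artinian subscheme we get a flat $Y$ and a map $Y\to M$ which is an isomorphism on closed fibers. Such a map is an isomorphism. Hence $M$ is flat, and so smooth, over $S$. Its geometric fibers are quintics, as $H^2(\oO)=H^1(\oO(1))=0$.

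Next we show that $M\cong\xX$. Spread $M$ and its twisted universal complex $\eE$ over a small open subset $V\subset B$. Quintics have trivial Brauer group, and being an equivalence is an open condition. So $M_v$ and $\xX_v$ are derived equivalent for $v\in V$. Through topological $K^1$, this gives a Hodge isometry of their groups $H^3(-,\ZZ)$ (see~\cite[Section~2]{AT}). By Voisin's theorem~\cite{Voi}, a very general quintic is determined among smooth quintics by this polarized Hodge structure. It also has no non-trivial automorphisms. So the finite unramified morphism $\mathrm{Isom}_V(M,\xX_V)\to V$ has generic degree one. As $V$ is normal, it has a unique section. We obtain an isomorphism $M\cong\xX$ over $S$, which is $G$-equivariant by uniqueness.

Finally we untwist $\eE$. It is twisted by a class $\xi\in H^2([\xX/G],\mathbb{G}_m)$ on the first factor. The complex
\[
p_{1*}\bigl(\eE\otimes(\oO(k)\boxtimes\oO(-k))\bigr)
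\]
is $\xi$-twisted of rank $\chi(e_k,\gamma)=\operatorname{rk}(\Phi_*^{-1}e_k)$. Taking its determinant, we see that this rank kills $\xi$. By Corollary~\ref{cor:Lambda} these ranks generate $\ZZ$. So $\xi=0$, and there is an untwisted equivariant universal complex. On the closed fiber it differs from $\mathcal{K}$ by an automorphism and a line bundle on the first factor. Automorphisms of $X$ act trivially on $N(X)$, and the proposition follows.
\end{proof}

By Lemma~\ref{lem:Fr}, $\Psi$ acts on $H^3(X)$ by an integer $r$. It is an isometry, so $r=\pm1$. After a shift we may assume that $r=1$. Since $\Psi_*$ is symplectic we have $\kappa_2=0$, and so
\begin{equation}\label{Psi}
\pm\Phi_*L^j=\Psi_*\equiv1+5(A+\kappa_3H^3)\pmod{25},\qquad A\in\ww.
\end{equation}

\subsection{The Fermat quintic}
In this subsection we are in case (b). For every subgroup of $G$, the equivariant kernel of $\Psi$ induces an autoequivalence of the equivariant derived category~\cite{Plo}. In particular it preserves the equivariant Euler form.

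\begin{lem}\label{lem:2}
The map $\Psi_*$ preserves $q$.
\end{lem}
\begin{proof}
Let $s\in\mathfrak{S}_5$ be a transposition. For $s$-equivariant objects, let $\chi_s(E,F)$ be the Euler characteristic of the invariant part of $\Ext^*(E,F)$. As $s$ acts by $-1$ on $H^0(K_X)$, Serre duality gives
\[
\chi_s(E,F)-\chi_s(F,E)=\chi(E,F).
\]
So $\chi_s(E,E)$ modulo $2$ is a quadratic form with polar form $\chi$. It takes the value $1$ on equivariant line bundles. Hence it agrees with $q$ on the subgroup which they generate. By (\ref{kernel}), this subgroup contains the class of $\Psi(\oO(k))$. Therefore $q(\Psi_*e_k)=\chi_s(\oO(k),\oO(k))=1$ for all $k$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:5}
We have $\kappa_3=0$ in $\FF_5$.
\end{lem}
\begin{proof}
Let $x_0,\dots,x_4$ be the line bundles of the coordinate hyperplanes, with their natural $\mu_5^5/\mu_5$-linearizations. Restricted to this subgroup, the class $u$ in (\ref{kernel}) becomes
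\[
u=\sum_nb_nx^n,\qquad n=(n_0,\dots,n_4).
\]
Here the exponent $n$ is determined by $|n|=\sum n_i\in\ZZ$ and by the residues of the $n_i$ modulo $5$. The integers $b_n$ are $\mathfrak{S}_5$-invariant, and $\sum b_n=1$. We define elements of $\FF_5$ by
\[
m_1=\sum b_nn_0^3,\qquad m_2=\sum b_nn_0^2n_1,\qquad m_3=\sum b_nn_0n_1n_2 .
\]

We have $\kappa_3\equiv\frac15\sum b_n|n|^3$ modulo $5$. The polynomial $|n|^3$ is the sum of the five cyclic shifts of
\[
R(n)=n_0^3+3n_0^2(n_1+n_2+n_3+n_4)+6n_0n_1(n_2+n_3).
\]
So on a free cyclic orbit of exponents, the sums of $|n|^3/5$ and of $R(n)$ agree modulo $5$. For a fixed exponent all the $n_i$ are congruent, and both quantities vanish modulo $5$. Hence
\begin{equation}\label{kappa}
\kappa_3=\sum b_nR(n)=m_1+2m_2+2m_3 .
\end{equation}

Let $\zeta=e^{2\pi i/5}$, $\nu=(0,0,1,1,3)$ and $g=\operatorname{diag}(\zeta^{\nu_i})$. The line on which the last three coordinates vanish meets $X$ in five isolated fixed points of $g$. Take two of them, $p$ and $p'$, and consider the $g$-equivariant class $\delta=[\oO_p]-[\oO_{p'}]$. The second term of (\ref{kernel}) kills $\delta$. The first term multiplies it by a virtual representation whose trace at $g$ is
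\[
f=\sum b_n\zeta^{n\cdot\nu}.
\]
The trace of $g$ on the equivariant Euler pairing of $\delta$ with itself is $2(1-\zeta)^2(1-\zeta^3)\neq0$. So $f\overline{f}=1$, and $f\in\ZZ[\zeta]$ is a root of unity by Kronecker's theorem. As $f\equiv1$ modulo $1-\zeta$, we have $f=\zeta^k$ for some $k$.

Now apply the ring homomorphism $\ZZ[\zeta]\to\FF_5[H]/H^4$ which sends $\zeta$ to $e^H$. It gives $\sum b_n(n\cdot\nu)^d=k^d$ in $\FF_5$ for $d\le3$. For $d=1$ the left side vanishes, by symmetry and $\sum\nu_i=5$. So $k=0$. For $d=3$ we then get
\[
0=29m_1+78m_2+18m_3=-(m_1+2m_2+2m_3).
\]
The lemma follows from (\ref{kappa}).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}
Proposition~\ref{prop:twist} gives $\Gm\subset\Gamma^{\dag}(X)$. By Corollary~\ref{cor:Lambda} and (\ref{Psi}) in case (a), we have $\Gamma^{\dag}(X)\subset G^+$. So (i) follows from Proposition~\ref{prop:closure}. For the Fermat quintic, (\ref{Psi}) in case (b) and Lemmas~\ref{lem:2} and~\ref{lem:5} give $\Gamma^{\dag}(X)\subset G^0=\overline{\Gm}$. This proves (ii).
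\end{proof}

\end{document}
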